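\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}
\newtheorem{lemma}{Lemma}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\disc}{\operatorname{disc}}

\title{Hamiltonian cycles in locally planar 5-connected graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every 5-connected graph embedded in a surface of Euler genus
$g\geq 1$ with face-width at least $3000g$ has a Hamiltonian cycle, and hence
a spanning tree of maximum degree 2. Thomassen conjectured that large
face-width suffices for 5-connected triangulations, and Yu proved this in
1997 with a bound exponential in $g$. Our result removes the restriction to
triangulations and makes the bound linear. Connectivity 5 is best possible
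for every $g\geq 3$.
\end{abstract}

\section{Introduction}

How small can the maximum degree of a spanning tree be in a well-connected
embedded graph? In the plane the answer is classical. Barnette \cite{Bar66}
found a spanning tree of maximum degree at most 3 in every 3-connected planar
graph, and Tutte \cite{Tut56} found a Hamiltonian cycle in every 4-connected
one. Biedl \cite{Bie13} showed how Barnette's tree emerges when the graph is
built up along its outer face. She used the same decomposition to bound the
degrees of a tree and of its co-tree simultaneously by 5, which Ortlieb and
Schmidt \cite{OS24} lowered to 4.

This paper pursues the opening question on other surfaces. Complete bipartite
graphs show that connectivity alone cannot work on all of them. One therefore
assumes that the graph is {\em locally planar}: its {\em face-width}, the
least number of times that a non-contractible closed curve meets it, is large
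in terms of the surface. Thomassen \cite{Tho94} and Ellingham and Gao
\cite{EG94} began this study with triangulations. Yu \cite{Yu97} proved that
locally planar graphs have spanning trees of maximum degree at most 4 if they
are 3-connected, and at most 3 if they are 4-connected. What has been missing
is the counterpart of Tutte's theorem:

\begin{conjecture}[cf.~\cite{Tho94,Yu97}]
\label{conj}
For every surface there is a number $w$ such that every 5-connected graph
embedded in it with face-width at least $w$ is Hamiltonian.
\end{conjecture}

Thomassen conjectured this for triangulations, and Yu \cite{Yu97} proved that
case with $w$ exponential in the genus. For general graphs, Thomas and Yu
settled the projective plane \cite{TY94} and the torus \cite{TY97}, where no
condition on the face-width is needed. We know of no earlier proof for any
surface of negative Euler characteristic.

We prove Conjecture~\ref{conj} for all surfaces, with $w=3000g$ for Euler
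genus $g$ (Theorem~\ref{thm:main}). The bound must grow with $g$, even for
triangulations \cite{AHL96}. The connectivity cannot be lowered either, by a
well-known example. Take a fine quadrangulation with $n$ vertices and join a
new vertex to the corners of each face. The result is 4-connected, but
deleting the $n$ old vertices leaves $n+g-2$ components, so it is not
Hamiltonian if $g\geq 3$.

Our approach is to grow the cycle one layer at a time. Each layer picks up
what the previous one missed, and leaves behind pieces with two neighbours
for the next. This technique comes from the theory of Tutte paths
\cite{Tut56,Tho83,TY94}, and the idea of spending the fifth unit of
connectivity on pieces with four neighbours is also used in \cite{TY97}. The
obstacle is that a layer can pick up pieces from only one of its sides, while
cutting a surface along a cycle leaves pieces on both. We therefore cut along
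a {\em necklace} of disjoint balls, each consisting of concentric layers
around a vertex. What remains is a single disc. We fill that disc first, and
then push the missed pieces to the centres of the balls, where they vanish.

Section~\ref{se:background} fixes the notation. Section~\ref{se:disc} explains
how to add a layer and uses this to fill a disc. Section~\ref{se:surface}
builds the necklace and proves the conjecture.

\section{Background}
\label{se:background}

Throughout, $\Sigma$ is a closed surface of Euler genus $g\geq 1$, we set
$w:=3000g$, and $G$ is a simple 5-connected graph embedded in $\Sigma$ with
face-width at least $w$. We use the following standard facts \cite{MT01}.
Every face of $G$ is an open disc bounded by a cycle. The faces at a vertex
$s$ form a closed disc, the {\em wheel} of $s$, whose interior meets $G$ only
in $s$ and its edges. A contractible simple closed curve $C$ bounds exactly
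one closed disc, denoted $\disc(C)$. In particular, two discs with disjoint
boundaries are disjoint or nested. Homotopies of curves fix their ends, and
homology is taken modulo 2.

The {\em radial graph} has a vertex for each vertex and each face of $G$, and
an edge of length $\frac12$ for each incidence. It is drawn in $\Sigma$ in the
natural way. A {\em walk} always means a walk in the radial graph, and $\dist$
is the resulting distance. Thus one {\em step} of length 1 leads from a vertex
of $G$ through a face to another vertex. The distance between two sets is
measured between the vertices of $G$ in them. Every edge of $G$ is homotopic
to a step, and every closed walk of length less than $w$ is contractible. A
walk can cross a cycle of $G$ only at a vertex.

\subsection{Regions}

A {\em virtual edge} is an extra edge drawn through a face between two of its
vertices. It may be parallel to an existing edge. After adding it, all faces
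are still bounded by cycles.

Suppose we add some virtual edges, cut $\Sigma$ along some edges, and keep one
of the pieces. This piece is a compact surface bounded by cycles, and we
identify it with the graph drawn on it. Several of its boundary vertices may
be copies of one vertex of $G$. We call the piece a {\em region} if it omits
some vertex of $G$ and all its virtual edges lie on its boundary. These
virtual edges are its {\em marks}. Distances {\em in a region} use only the
faces of that region, so they are no smaller than in $G$. Since $G$ is
5-connected and a vertex is omitted, we have:

\begin{observation}
\label{obs:five}
Every non-empty set of interior vertices of a region has at least five
neighbours outside the set.
\end{observation}

\begin{definition}
A subgraph $\Gamma$ {\em fills} a region $M$ if it contains all marks and every
component $K$ of $M-V(\Gamma)$ is a {\em pocket}, which means:
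\begin{itemize}
\item $K$ has exactly two neighbours $u,u'$ in $M$.
\item The vertices of $K$ on the boundary of $M$ are the inner vertices of one
path $B$ from $u$ to $u'$ along a boundary cycle.
\item $K$, together with its edges to $u$ and $u'$, can be drawn in a closed
disc so that $B$ runs along the boundary circle.
\end{itemize}
\end{definition}

\subsection{Tutte paths}

All our paths come from the following theorem of Thomassen \cite{Tho83}; see
also \cite{CN86}.

\begin{theorem}[Thomassen]
\label{thm:Thomassen}
Let $H$ be a 2-connected plane graph. Let $a$ be a vertex and $e$ an edge of
its outer cycle, and let $b\neq a$ be a vertex. Then there is a path $P$ from
$a$ to $b$ through $e$ such that every component of $H-V(P)$ has at most three
neighbours, and at most two if it meets the outer cycle.
\end{theorem}

\begin{lemma}
\label{lem:tutte}
Let $J$ be a graph drawn in a closed disc, let $B$ be a path from $a$ to
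$b\neq a$ that runs along the boundary circle, and let $U$ be a set of at most
two further vertices on that circle. Let $e$ be an edge on the circle that lies
on some path from $a$ to $b$ in $J-U$. Then such a path $P$ can be chosen so
that every component $K$ of $J-U-V(P)$ satisfies one of the following:
\begin{enumerate}
\item $K$ is disjoint from $B$ and has at most four neighbours in $J$.
\item $K$ has exactly two neighbours in $J$, both on $B$, and meets $B$ in the
inner vertices of the subpath between them.
\end{enumerate}
\end{lemma}
\begin{proof}
Remove parallel edges, keeping $e$. All paths from $a$ to $b$ in $J-U$ pass
through the same chain of blocks. They enter and leave each block on its outer
face, because $a$ and $b$ lie on the boundary circle. Apply
Theorem~\ref{thm:Thomassen} to each block of the chain that is not a single
edge, prescribing $e$ in the block that contains it. Concatenate the resulting
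paths and the single edges to obtain $P$.

Every other part of $J-U$ is attached to the chain by at most one vertex.
Hence every component $K$ has at most three neighbours in $J-U$, and at most
two if it has a vertex on the outer face of $J-U$. The latter holds whenever
$K$ is adjacent to $U$. So $K$ has at most four neighbours in $J$.

Suppose that $K$ contains a vertex $z$ of $B$. Then $K$ is not adjacent to any
$u\in U$: the vertices $a,z,b,u$ occur in this order on the circle, so every
path from $z$ to $u$ meets $P$. Thus $K$ has at most two neighbours. These must
be the nearest vertices of $P$ on either side of $z$ along $B$. As this holds
for every such $z$, we obtain (2).
\end{proof}

\section{Filling a disc via collars}
\label{se:disc}

We first describe the layers, and the places where the cycles of two
consecutive layers can be joined.

\subsection{Collars and gates}

\begin{definition}
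A {\em collar} $(Z,Y)$ is a closed annulus, in $\Sigma$ or in a region, bounded
by disjoint cycles $Z$ and $Y$, such that all its virtual edges lie on $Z$, and
every edge of $Y$ lies on a face of the annulus that has a vertex on $Z$.
\end{definition}

Orient $Z$ and $Y$ in the same sense. Call a vertex of $Y$ {\em active} if it
has an edge in the collar that is not on $Y$. Let $v_1,\dots,v_m$ be the active
vertices in order, with indices modulo $m$. Since faces are bounded by cycles,
$m\geq 2$. Let $\alpha_i$ be the path on $Y$ from $v_i$ to $v_{i+1}$, let $F_i$
be the face of the collar along $\alpha_i$, and fix a vertex $p_i$ of $F_i$ on
$Z$.

The faces $F_i$ are distinct. For if $F_i=F_j$ with $i\neq j$, then a curve
through this face from an edge of $\alpha_i$ to an edge of $\alpha_j$ cuts off
a disc that misses $Z$ and contains an active vertex $v$. All other faces in
this disc miss $Z$, so both edges of $Y$ at $v$ lie on $F_i$. This is
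impossible, as $v$ is active and $F_i$ is bounded by a cycle.

Draw a curve in each $F_i$ from the middle of an edge of $\alpha_i$ to $p_i$.
These curves cut the collar into $m$ {\em cells}, one for each active vertex.
The cell of $v_i$ meets $Z$ in the stretch from $p_{i-1}$ to $p_i$, called the
{\em bay} of $v_i$. The bays partition the edges of $Z$. A bay may be a single
vertex, or all of $Z$.

A {\em link} is a path in the collar from $Y$ to $Z$ with no inner vertex on
either cycle. Call the index $i$ a {\em gate} if $v_i$ and $v_{i+1}$ have
disjoint links. Its {\em base} is the union of the bays of $v_i$ and $v_{i+1}$.
So each edge of $Z$ lies in the base of at most two gates.

\begin{lemma}
\label{lem:gates}
\begin{enumerate}
\item If $i$ is not a gate, then all links from $v_i$ and $v_{i+1}$ end at
$p_i$. If neither $i$ nor $i+1$ is a gate, then $p_i=p_{i+1}$.
\item If there are five disjoint links, then there are at least five gates.
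\item A subpath of $Y$ whose ends have distance more than 10 contains
$\alpha_i$ for at least three gates $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Links from different active vertices lie in different cells, so they can share
only their end on $Z$. Follow the boundary of $F_i$ from $v_i$ and from
$v_{i+1}$, away from $\alpha_i$. A cell has only one active vertex, so in both
directions we reach $Z$ before returning to $Y$, and obtain a link. If $i$ is
not a gate, then all links from $v_i$ and $v_{i+1}$ have the same end. The two
links just found then form, with $\alpha_i$, the entire boundary of $F_i$, so
this end is $p_i$. This proves (1).

By (1), there is a gate between any two cyclically consecutive links among five
disjoint ones, which proves (2).

For (3), suppose the subpath contains $\alpha_i$ for at most two gates. Each of
these can be passed in one step, and so can an incomplete $\alpha_i$ at either
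end. What remains are at most three stretches of non-gates. By (1), each can be
passed in two steps via a vertex of $Z$. This takes at most 10 steps in total.
\end{proof}

To {\em open} a gate $i$, draw a virtual {\em gate edge} $(v_i,v_{i+1})$ in
$F_i$ and use it in $Y$ instead of $\alpha_i$. The inner vertices of $\alpha_i$
become {\em hidden}. We never open two consecutive gates.

Let $Y'$ be the cycle that results from opening some gates. Join each vertex of
$Y'$ to a vertex of $Z$, its {\em foot}, by a curve called its {\em spoke}. A
vertex of $\alpha_i-v_{i+1}$ is joined through $F_i$ to $p_i$, except that for
an opened gate $i$ the vertex $v_i$ is joined through $F_{i-1}$ to $p_{i-1}$.
The spokes can be drawn without crossings. For a subpath of $Y'$, the spokes at
its ends cut a {\em sector} out of the annulus between $Z$ and $Y'$. The part
of $Z$ in this sector is the {\em base} of the subpath. For a gate edge this is
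the base of its gate.

\subsection{Adding one layer}

The next lemma is our main tool.

\begin{lemma}
\label{lem:layer}
Let $M$ be a region, let $Z$ be a boundary cycle with at least one mark, and let
$(Z,Y)$ be a collar with $Y$ in the interior of $M$. Open one or more gates
whose bases contain no mark. Let $M'$ be the region left after removing the
annulus between $Z$ and $Y'$, so that $Y'$ is on its boundary. Assume that
$\Gamma$ fills $M'$, and that
\begin{itemize}
\item[$(\ast)$] each of the paths into which the vertices of $\Gamma$ divide $Y'$
has at most one mark in its base.
\end{itemize}
Then there is a cycle $C$, made of edges of $M$ and gate edges, such that:
\begin{enumerate}
\item $C\cap\Gamma$ consists exactly of the gate edges and their ends.
\item $C$ traverses all marks of $Z$ in the same order and direction as $Z$.
Each gate edge comes between the same marks as its base.
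\item $C\cup\Gamma$ without the gate edges fills $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
The gate edges are marks of $M'$, so they belong to $\Gamma$. The base of an
opened gate has at least two vertices and omits a mark, so it is a path with
distinct ends. Hence no base in $(\ast)$ is all of $Z$, and the corresponding
sectors are closed discs.

Consider one of the paths in $(\ast)$, with ends $u,u'$ and base $B$ from $a$
to $b$. Let $J$ be the graph in its sector. If the path has inner vertices,
they lie in one pocket, whose neighbours are $u$ and $u'$. In that case glue the
drawing of this pocket to the sector along the path, and add it to $J$. Now $J$
is drawn in a closed disc with $B$, $u'$ and $u$ on the boundary circle. Only
$a,b,u,u'$ can have edges in $M$ outside $J$. We choose a path $P$ from $a$ to
$b$ as follows.
\begin{itemize}
\item Suppose the path from $u$ to $u'$ is a gate edge $e$. The two disjoint
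links, extended along $B$, give a path from $a$ to $b$ through $e$. Apply
Lemma~\ref{lem:tutte} with $U=\emptyset$.
\item Otherwise, if $a\neq b$, apply Lemma~\ref{lem:tutte} with $U=\{u,u'\}$.
Let $e$ be the mark on $B$ if there is one, and any edge of $B$ if not.
\item Otherwise let $P$ be the single vertex $a=b$.
\end{itemize}
These paths concatenate to a cycle $C$ that satisfies (1). By planarity, $P$
cannot traverse an edge of $B$ backwards, so (2) holds.

A component of $M-V(C\cup\Gamma)$ is either an old pocket at another boundary
cycle, or a component $K$ of some $J-\{u,u'\}-V(P)$. If $K$ missed $B$, it would
consist of interior vertices of $M$ and have at most four neighbours,
contradicting Observation~\ref{obs:five}. So $K$ meets $B$, and it is a pocket
by Lemma~\ref{lem:tutte}.
\end{proof}

If $\Gamma$ is a cycle and only one gate is opened, then the subgraph in (3) is
again a cycle.

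\subsection{Scattered discs}

Let $\Delta$ be a region that is a disc, with boundary cycle $Z$. Deleting the
marks from $Z$ leaves paths, called the {\em sides}. Call two sides {\em apart}
if they are neither equal nor consecutive. We say that $\Delta$ is {\em
$k$-scattered} if it has at least five marks, and any two sides that are apart
have distance more than $k$ in $\Delta$. In that case, if two vertices of $Z$
have distance at most $k$ in $\Delta$, then one of the two parts into which they
divide $Z$ has at most one mark.

\begin{lemma}
\label{lem:central}
An 8-scattered disc $\Delta$ has a collar $(Z,Y)$ such that every side contains
the base of a gate.
\end{lemma}
\begin{proof}
Let $H$ be the union of $Z$ and the boundaries of all faces of $\Delta$ that meet
$Z$. We can add these boundary cycles in their order around each vertex of $Z$,
so that each shares an edge with an earlier cycle. Hence $H$ is 2-connected, and
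its faces are bounded by cycles.

Number the sides cyclically modulo their number $q\geq 5$. Label each vertex of
$Z$ by its side, and every other vertex of $H$ by some side at distance 1. Two
vertices on a common face of $\Delta$ get sides at distance at most 3, hence
equal or consecutive labels. So the label changes by $-1$, $0$ or $1$ along each
directed edge of $H$. These changes sum to $q$ along $Z$, and therefore to a
non-zero value along the boundary $Y$ of some inner face of $H$. It follows that
all $q$ labels occur on $Y$. So this face of $H$ is not a face of $\Delta$.
Therefore $Y$ is disjoint from $Z$, and $(Z,Y)$ is a collar.

We claim that each bay has at most one mark. Its ends have distance at most 2.
If it had two marks, then the rest of $Z$, which contains all $p_i$, would lie
within two consecutive sides. Every vertex of $Y$ is one step from some $p_i$,
so at most four labels would occur on $Y$, a contradiction.

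Let $S$ be a side. By the claim there are consecutive vertices
$p_a,\dots,p_b$ on $S$, joined by bays within $S$, such that $p_{a-1}$ lies on
the side before $S$ and $p_{b+1}$ on the side after it. If no $i$ with $a<i<b$
were a gate, then $p_{a+1}=\dots=p_{b-1}$ by Lemma~\ref{lem:gates}(1). Then
$p_{a-1}$ and $p_{b+1}$ would have distance at most 8, which is impossible. So
there is such a gate, and its base lies in $S$.
\end{proof}

\begin{lemma}
\label{lem:inherit}
Let $\Delta$ be $k$-scattered with $k\geq 8$, and take the collar of
Lemma~\ref{lem:central}. Choose one or more sides that are pairwise apart, and
open one gate with its base in each. Let $\Delta'$ be the disc bounded by $Y'$.
\begin{enumerate}
\item If at least five gates are opened, then $\Delta'$ is $(k-2)$-scattered.
\item If $\Gamma$ fills $\Delta'$ and has two vertices on $Y'$ whose feet lie on
sides that are apart, then $(\ast)$ holds.
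\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let two vertices of $Y'$ have distance at most $k-2$ in $\Delta'$. Their feet
have distance at most $k$ in $\Delta$. So one of the two paths between them on
$Y'$ has a base with at most one mark. This base meets at most one chosen side,
and hence the path contains at most one gate edge.

(2) Let $u,u'$ be the ends of a path in $(\ast)$. They lie on a common face of
$\Delta'$. This is clear if the path is an edge. Otherwise they are the two
neighbours of a pocket $K$. Some face at $u$ lies between an edge that leads
into $K$ and one that does not, and its boundary cycle must pass through $u'$.

So the feet of $u$ and $u'$ have distance at most 3, and either the base of the
path or the rest of $Z$ has at most one mark. The rest of $Z$ contains the feet
of all vertices of $\Gamma$ on $Y'$, so it has at least two marks.
\end{proof}

The following result is in the spirit of a theorem of B\"ohme and Harant
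\cite{BH98}, who route Hamiltonian cycles along far-apart faces of 5-connected
plane triangulations.

\begin{theorem}
\label{thm:disc}
Every 8-scattered disc is filled by a cycle.
\end{theorem}
\begin{proof}
Take the collar of Lemma~\ref{lem:central} and two gates $i,j$ whose bases lie in
sides that are apart. Open only $i$, with gate edge $f$, and let $\Delta'$ be the
disc bounded by $Y'$. Apply Lemma~\ref{lem:tutte} to $\Delta'$ with $B=Y'-f$ and
$U=\emptyset$, letting $e$ be an edge of $Y'$ at $v_j$. The resulting path and $f$
form a cycle $\Gamma$, which fills $\Delta'$ by Observation~\ref{obs:five}. It
contains $v_i$ and $v_j$, so $(\ast)$ holds by Lemma~\ref{lem:inherit}(2). Now
apply Lemma~\ref{lem:layer}.
\end{proof}

\section{On locally planar graphs}
\label{se:surface}

We now cut $\Sigma$ into one scattered disc and a number of balls.

\subsection{Balls}

\begin{definition}
A {\em ball} with centre $s\in V(G)$ is a disc $\disc(Y_n)$, $n\geq 2$, together
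with cycles $Y_1,Z_1,Y_2,\dots,Z_{n-1},Y_n$ as follows.
\begin{itemize}
\item $Y_1$ bounds the wheel of $s$. In one face at $s$, a virtual edge joins the
two neighbours of $s$. Using it in place of the path of $Y_1$ on that face gives
$Z_1$, and hides the inner vertices of that path.
\item For $2\leq j\leq n$, $(Z_{j-1},Y_j)$ is a collar with $Z_{j-1}$ inside
$\disc(Y_j)$. A gate of this collar is {\em admissible} if its base avoids the
virtual edge of $Z_{j-1}$.
\item For $2\leq j<n$, $Z_j$ arises from $Y_j$ by opening one admissible gate.
\end{itemize}
The ball has {\em radius at most $r$} if every curve in it from $s$ to a vertex of
$Y_n$ is homotopic to a walk of length at most $r$.
\end{definition}

Each $Y_j$ is a cycle of $G$. No gate of the outermost collar is opened yet.
Hidden vertices delay the growth of a ball, so the gates must be chosen with care
if we want to control its shape.

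\begin{lemma}
\label{lem:balls}
Let $s\in V(G)$, and let $r$ be an integer with $2\leq r\leq w/2-20$.
\begin{enumerate}
\item Some ball with centre $s$ and radius at most $r+12$ contains every vertex of
the radial graph within distance $r$ of $s$.
\item Given two shortest walks of length $r+1$ that start at $s$, there is a ball
with centre $s$ and radius at most $r$ that is {\em aimed} along both. This means
that if one of these walks ends outside the ball, then its first $r$ steps lie in
the ball and end on its boundary.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\ell_j$ and $h_j$ be the smallest and the largest distance from $s$ to a
vertex of $Y_j$, so $\ell_1=h_1=1$. We first show how to obtain $Y_{j+1}$ from
$Z_j$ whenever $h_j\leq r+11$.

Let $H$ be the union of $Z_j$ and the boundaries of all faces outside $\disc(Z_j)$
that meet $Z_j$, where faces are taken with the virtual edges present. As in
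Lemma~\ref{lem:central}, $H$ is 2-connected. Each edge of $H$, together with
shortest walks from $s$ to its ends, forms a contractible curve, because
$2h_j+3<w$. So all cycles of $H$ are contractible.

Choose a cycle $Y_{j+1}$ of $H$ whose disc $D$ contains $\disc(Z_j)$ and is maximal.
Then $H\subseteq D$. Otherwise a path of $H$ outside $D$ forms two new cycles with
$Y_{j+1}$. By maximality neither of their discs contains $D$, so the three discs
have disjoint interiors and form a sphere, contradicting $g\geq 1$. Therefore $D$
contains all faces that meet $Z_j$. It follows that $(Z_j,Y_{j+1})$ is a collar,
that $D$ properly contains $\disc(Y_j)$, and that $\ell_{j+1}\geq\ell_j$ and
$h_{j+1}\leq h_j+1$.

Every vertex of $Y_{j+1}$ is one step, within $D$, from a vertex of $Y_j$. As short
closed walks are contractible, induction shows that every curve in $D$ from $s$ to
a vertex of $Y_{j+1}$ is homotopic to a shortest walk. So $D$ has radius at most
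$h_{j+1}$.

Consequently, a step with both ends on $Y_{j+1}$ is homotopic to a curve in $D$.
Since some closed walk is non-contractible, some vertex of $G$ lies outside $D$.
Five internally disjoint paths from $s$ to this vertex contain five disjoint links
of the collar. By Lemma~\ref{lem:gates}(2) there are at least five gates, and at
least three of them are admissible.

(1) We keep $h_j-\ell_j\leq 12$. While the difference is below 12, any choice of
$Z_j$ will do. If it equals 12, follow $Y_j$ from a vertex at distance $h_j$ from
$s$ to the first vertex at distance $\ell_j+1$. By Lemma~\ref{lem:gates}(3) this
path contains $\alpha_i$ for an admissible gate $i$, which we open. No vertex at
distance $\ell_j$ is hidden, so $\ell_{j+1}>\ell_j$ and the difference does not
grow. The discs grow strictly, so eventually $\ell_n\geq r$. Stop at the first such
$n$. Then $h_n\leq r+12$, and no walk from $s$ of length at most $r$ leaves the ball.

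(2) Take $n=r$, and choose each $Z_j$ so that it hides the $j$th vertex after $s$ of
neither walk. This is possible, since there are at least three choices and each
vertex rules out at most one.

Let $s=x_0,x_1,\dots,x_{r+1}$ be the vertices of $G$ on one of the walks, with
$x_{r+1}$ outside the ball. Since $h_j\leq j$, none of $x_{j+1},\dots,x_{r+1}$ lies
on $Y_j$, so all of them lie outside $\disc(Y_j)$. The first step lies in the wheel
and ends on $Y_1$. Suppose that $x_{j-1}\in Y_{j-1}$, and hence $x_{j-1}\in Z_{j-1}$,
where $2\leq j\leq r$. The face of the step to $x_j$ lies outside $\disc(Y_{j-1})$, so
it contains no virtual edge. It meets $Z_{j-1}$, so it lies in $\disc(Y_j)$. As
$x_{j+1}$ is outside that disc, $x_j\in Y_j$. The claim follows by induction.
\end{proof}

\subsection{A shortest cut graph}

Let $X$ be a connected subgraph of the radial graph whose cycles generate
$H_1(\Sigma)$, with as few edges as possible. Subgraphs of this kind arise from
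tree--co-tree decompositions \cite{Epp03}. Shortest ones were studied by Erickson
and Har-Peled \cite{EH04}, who use exchange arguments similar to the one below.

By minimality, $X$ has minimum degree at least 2, and its cycle space maps
isomorphically onto $H_1(\Sigma)$. This space has dimension $g$, so $X$ has at most
$2g-2$ vertices of degree 3 or more. Call them {\em nodes}. If $g=1$, declare any one
vertex of $X$ a node. The nodes divide $X$ into {\em branches}. For a vertex $x$ on a
branch, let $t(x)$ be the length along the branch from $x$ to its nearer end.

\begin{lemma}
\label{lem:cutgraph}
\begin{enumerate}
\item If $x,y\in X$ and $\dist(x,y)<t(x)$, then $y$ lies on the branch of $x$, and the
part of the branch between them is a shortest walk.
\item If a ball $D$ has centre $s\in X$ and radius at most $r<t(s)/3$, then
$X\cap D$ lies on the branch of $s$, within length $r$ of $s$.
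\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q$ be a walk between distinct vertices $x,y$ of $X$. There is a unique set $T$ of
edges of $X$ such that $T+Q$ is a null-homologous cycle modulo 2. It contains a path
from $x$ to $y$. The nodes together with $x$ and $y$ divide $X$ into {\em pieces}, and
$T$ is a union of pieces.

We claim that no piece $S\subseteq T$ is longer than $Q$. Remove the edges and inner
vertices of $S$ from $X$, and add $Q$. The result is connected, because $(T-S)+Q$ joins
the ends of $S$. It still generates $H_1(\Sigma)$, because a cycle $c$ through $S$ can
be replaced by $c+T+Q$. The claim follows from the minimality of $X$.

For (1), let $Q$ be a shortest walk. The first piece of the path in $T$ is too short to
reach a node, so it ends at $y$, and it is no longer than $Q$.

For (2), all vertices of $X$ on the boundary of $D$ lie in the stated stretch, by (1).
Now $X$ has no vertex of degree 1 and no cycle in $D$. So any other vertex of $X\cap D$
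lies on a path $T\subseteq X\cap D$ with distinct ends $y,y'$ on the boundary. This path
is homotopic to a walk of length at most $2r$. Since $t(y)>2r$, the claim shows that $T$
reaches no node. So $T$ is the part of the branch between $y$ and $y'$.
\end{proof}

\subsection{The necklace}

A {\em tie} is a virtual edge that joins boundary vertices of two different balls and
otherwise avoids all balls.

\begin{lemma}
\label{lem:necklace}
There are pairwise disjoint balls and pairwise disjoint ties such that the graph $N$
with the balls as vertices and the ties as edges satisfies the following.
\begin{itemize}
\item[(N1)] $N$ is connected, with minimum degree at least 2 and girth at least 5. Its
cycle space maps isomorphically onto $H_1(\Sigma)$.
\item[(N2)] Balls that are not adjacent in $N$ have distance more than 32.
\item[(N3)] Every ball has radius at most $w/2-488$, and every tie has an end on a ball
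of radius at most 80.
\end{itemize}
\end{lemma}
\begin{proof}
We cover the nodes of $X$ by big balls, and then string small balls along parts of the
branches.

\medskip\noindent{\em Big balls.}
For each node take a pair $(s,250)$, where $s\in V(G)$ is within distance $\frac12$ of the
node. Suppose two pairs $(s,R)$ and $(s',R')$ satisfy $\dist(s,s')<R+R'+500$. Choose a vertex
$s''$ within distance $R'$ of $s$ and $R+500$ of $s'$, and replace both pairs by
$(s'',R+R'+500)$. Everything within distance $R$ of $s$, or $R'$ of $s'$, is within distance
$R+R'+500$ of $s''$. Repeat this as long as possible. The sum of $R+500$ over all pairs never
changes and is at most $1500g$. So in the end $R\leq w/2-500$ for every pair.

Apply Lemma~\ref{lem:balls}(1) to each pair. The boundaries of these balls have distance at
least $500-24=476$ from each other. Keep only the maximal balls, and call them {\em big}. They
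are disjoint, and any two have distance at least 476. Each contains a node, and their union $U$
contains everything within distance 249 of a node. Hence $t(x)>249$ for every vertex $x$ of $X$
outside $U$.

\medskip\noindent{\em Runs.}
A {\em run} is a maximal sequence of consecutive vertices of $G$ on a branch that all have
distance at least 81 from $U$. Its first and last vertex have distance exactly 81 from $U$.

A vertex within distance 81 of $U$ is that close to only one big ball. Give it a {\em tether}: a
shortest walk to this ball, followed by a curve in the ball to its centre. Give each node a tether
inside its big ball as well.

A step of a branch that is not part of a run joins two vertices tethered to the same ball, and it
forms a contractible curve with their tethers. Indeed, either all this happens inside the ball, or
the curve is homotopic to a closed walk of length at most $2(w/2-488+81)+1<w$.

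Let $W$ be the set of centres of big balls. Each branch and each run, extended by the tethers at its
ends, represents a class in the relative homology group $H_1(\Sigma,W)$. By the previous paragraph,
the class of a branch is the sum of the classes of its runs. The branches span $H_1(\Sigma,W)$,
because $X$ is connected, generates $H_1(\Sigma)$, and has a node in every big ball.

Choose a basis consisting of branches. One at a time, replace each of them by one of its runs that is
not spanned by the other basis elements. This gives a basis of runs, {\em no two on the same branch}.
View these runs as the edges of a multigraph $N_0$ on $W$. Since they form a basis, $N_0$ is connected
and its cycle space maps isomorphically onto $H_1(\Sigma)$. Repeatedly delete vertices of degree 1 from
$N_0$, and discard the corresponding balls and runs.

Each remaining run has length at least 314. If it joins two different balls, this holds because
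$476-2\cdot 81=314$. If it is a loop of $N_0$, it forms a non-contractible curve with its tethers, so its
length is at least $w-2(w/2-488+81)$.

\medskip\noindent{\em Small balls.}
Consider a remaining run. At each of its two ends, centre a ball of radius at most 80 that is aimed along
the run and along the tether. Set aside the first 81 and the last 81 vertices of the run. At least 153
remain. Split off blocks of 33 consecutive vertices until the number left is odd and at most 97, and let
the rest be a final block. This gives at least two blocks, each with $2r+1$ vertices for some
$16\leq r\leq 48$. At the middle of each block, centre a ball of radius at most $r$ that is aimed along the
run in both directions. These balls exist by Lemma~\ref{lem:balls}(2), since the walks involved are shortest
walks by Lemma~\ref{lem:cutgraph}(1).

All these centres have $t>249$. So by Lemma~\ref{lem:cutgraph}(2), a small ball contains no node and no centre
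of another small ball. Its boundary misses $U$, and every big ball contains a node, so it is disjoint from $U$.

Let two small balls have centres $s,s'$ and radius bounds $r,r'\leq 80$. If they lie on different runs, and hence
on different branches, then $\dist(s,s')>249$ by Lemma~\ref{lem:cutgraph}(1). If they lie on the same run, that
lemma shows that $\dist(s,s')$ is at least the minimum of 249 and their distance along the run. The latter is
$r+r'+1$ for consecutive balls, and at least $r+r'+34$ otherwise. So the small balls have disjoint boundaries. As
none contains another, they are disjoint, and they have distance more than 32 unless they are consecutive on a run.

A ball centred in a block has distance at least $81-48=33$ from $U$. A ball centred at the end of a run has distance
at least $476-81-80$ from every big ball other than the one reached by its tether.

Every walk along which we aimed ends outside its ball, by Lemma~\ref{lem:cutgraph}(2) or because it ends in $U$. Hence
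a run with its tethers passes from a big ball through the small balls of the run to a big ball. It gets from each ball
to the next in a single step. The face of this step has vertices in two balls, so it lies in none. Draw a tie along the
step.

Now $N$ arises from $N_0$ by subdividing each edge at least four times, which gives (N1). We have verified (N2), and (N3)
is clear. Finally, no two ties share a vertex or a face, since by (N2) this would give a triangle in $N$.
\end{proof}

\subsection{Cutting along the necklace}

Once a gate has been opened in the outermost collar of a ball, we write $Z_n$ for the resulting cycle.

\begin{lemma}
\label{lem:cut}
One can open an admissible gate in the outermost collar of each ball of the necklace so that the following holds.
Removing the interior of $\disc(Z_n)$ for every ball and cutting along all ties leaves a 10-scattered disc $\Delta$.
\end{lemma}
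\begin{proof}
First remove the interiors of the entire balls and cut along the ties, and call the result $\Delta_0$. Draw $N$ in $\Sigma$
with its vertices at the centres and its edges along the ties. By (N1) no non-empty set of edges of $N$ is a null-homologous
cycle, so $N$ has only one face. Thus $\Delta_0$ is connected. Its Euler characteristic is $(2-g)-(1-g)=1$, so it is a disc.
Its marks are the two copies of each tie. We call its sides {\em arcs}. They correspond to the corners of the face of $N$.

\medskip\noindent{\em $\Delta_0$ is 32-scattered.}
There are at least five marks by (N1). Suppose a walk of length at most 32 in $\Delta_0$ joins two different arcs. By (N2),
their balls are equal or adjacent. Add to $N$ an edge $\gamma$ through its face, between the two corresponding corners. Let $c$
be the loop $\gamma$ if the balls are equal, and otherwise the cycle formed by $\gamma$ and the edge of $N$ between them. By (N3),
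$c$ is homotopic to a closed walk of length at most $32+1+2\cdot 80+2(w/2-488)<w$. So $c$ bounds a disc.

The graph $N+\gamma$ has two faces, one on each side of $\gamma$, and exactly one of them lies in $\disc(c)$. Thus $c$ is the only
cycle of $N+\gamma$ in this disc. As $N$ has no vertex of degree 1, no other edge lies in the disc either. So $c$ is the entire
boundary of that face, and the two arcs are consecutive.

\medskip\noindent{\em Choosing the gates.}
For each ball choose one of its arcs $A$, and let $A^-$ and $A^+$ be the arcs before and after it. These belong to two different,
non-adjacent balls, by (N1). So they have distance at least 33 in $G$. Let $a$ be the last vertex of $A$ within distance 10 of $A^-$
in $\Delta_0$, and let $b$ be the first within distance 10 of $A^+$.

Then $a$ comes strictly before $b$. Otherwise the two walks would meet in the disc $\Delta_0$, and $A^-$ and $A^+$ would have distance
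at most 20. Moreover $\dist(a,b)\geq 13$, so the part of $A$ strictly between $a$ and $b$ has ends at distance at least 11. By
Lemma~\ref{lem:gates}(3), it contains the path $\alpha_i$ of an admissible gate. Open this gate. Note that $\alpha_i$ has distance more
than 10 in $\Delta_0$ from every arc other than $A$.

\medskip\noindent{\em $\Delta$ is 10-scattered.}
The disc $\Delta$ arises from $\Delta_0$ by attaching one new face along each chosen path $\alpha_i$. The gate edge is a new mark and
splits its arc into two sides. These two sides are consecutive, so we only need to consider a walk of length at most 10 in $\Delta$ between
sides that come from different arcs.

This walk meets no chosen path $\alpha_i$. Otherwise, take a minimal subwalk between a chosen path and an arc that does not contain that path.
It uses no new face, so it lies in $\Delta_0$, contradicting the choice of the gates. Hence the whole walk lies in $\Delta_0$, and it joins some
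arc $A$ to $A^+$. By the choice of $a$ and $b$, its end on $A$ comes after the gate of $A$, if there is one. Likewise its end on $A^+$ comes before
the gate of $A^+$, if there is one. So the two sides are consecutive.
\end{proof}

\subsection{Putting it all together}

\begin{theorem}
\label{thm:main}
Every 5-connected graph embedded in a surface of Euler genus $g\geq 1$ with face-width at least $3000g$ has a Hamiltonian cycle.
\end{theorem}
\begin{proof}
Take the necklace of Lemma~\ref{lem:necklace} and the disc $\Delta$ of Lemma~\ref{lem:cut}. The marks of $\Delta$ are the copies of the ties and one
gate edge for each ball.

\medskip\noindent{\em Filling the disc.}
For each ball, choose the side of $\Delta$ that follows its gate edge. Each chosen side begins at a gate edge and ends at a tie, so the chosen sides are
pairwise apart. There are at least five of them. Take the collar of Lemma~\ref{lem:central}, and open one of its gates in each chosen side. Call the new gate
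edges {\em connectors}.

By Lemma~\ref{lem:inherit}(1), the inner disc $\Delta'$ is 8-scattered. By Theorem~\ref{thm:disc} it is filled by a cycle $\Gamma$, which contains all connectors.
So $(\ast)$ holds by Lemma~\ref{lem:inherit}(2), and Lemma~\ref{lem:layer} gives a cycle $C$.

\medskip\noindent{\em Gluing.}
Delete the copies of the ties from $C$. By Lemma~\ref{lem:layer}(2), this leaves one path for each arc, joining the two ends of that arc. Now undo the cuts along
the ties and erase the ties. The only vertices identified are the ends of these paths. The paths of each ball $D$ close up to a cycle $C_D$, and these cycles are
disjoint. Each $C_D$ contains the gate edge of $D$ and meets $\Gamma$ in exactly one connector.

So the union of $\Gamma$ and all $C_D$, without the connectors, is a single cycle. Gluing does not affect the pockets, since all identified vertices lie on this
cycle. Hence it fills the region obtained from $\Sigma$ by removing the interior of $\disc(Z_n)$ for every ball.

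\medskip\noindent{\em Moving inwards.}
Suppose that a cycle fills the current region, and that some ball contributes the boundary cycle $Z_j$ with $j\geq 2$. Apply Lemma~\ref{lem:layer} to the collar
$(Z_{j-1},Y_j)$. Its opened gate is admissible, and $(\ast)$ holds because $Z_{j-1}$ has only one mark. We obtain a cycle that fills the larger region in which $Z_j$
is replaced by $Z_{j-1}$. Repeat this until every ball contributes its cycle $Z_1$.

Now the only vertices outside the region are the centres. A pocket would have at most three neighbours in $G$: two in the region, and one centre. These would separate
it from the other centres, so there is no pocket. Thus the cycle contains all vertices except the centres. Its only virtual edges are one for each ball, joining two
neighbours of the centre. Replacing each by the two edges through that centre gives a Hamiltonian cycle of $G$.
\end{proof}

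\section{Conclusion}

We have shown that face-width linear in the genus makes a 5-connected graph Hamiltonian. Together with Tutte's theorem for the sphere, this proves Conjecture~\ref{conj}.
Combined with Yu's results, it gives spanning trees of maximum degree at most 4, 3 and 2 in locally planar graphs of connectivity 3, 4 and 5, respectively.

We made no attempt to optimize the constant 3000. The linear dependence on $g$ enters when the nodes of the cut graph are merged into big balls, and it would be interesting
to know whether face-width $O(\log g)$ is enough. Two further questions are whether these graphs are Hamiltonian-connected, as Kawarabayashi \cite{Kaw04} showed for
triangulations, and whether the cycle can be found in linear time on a fixed surface.

\end{document}
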